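\documentclass[prd,onecolumn,amssymb,11pt,aps]{revtex4-1}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\TT}{{\mathbb{T}}}
\newcommand{\E}{{\mathbb{E}}}
\newcommand{\dd}{{\rm d}}
\newcommand{\PT}{{\mathcal{PT}}}
\newcommand{\A}{{\mathcal{A}}}
\newcommand{\B}{{\mathcal{B}}}
\newcommand{\D}{{\mathcal{D}}}
\newcommand{\G}{{\mathcal{G}}}
\newcommand{\LL}{{\mathcal{L}}}
\newcommand{\N}{{\mathcal{N}}}
\newcommand{\vr}{\varrho}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\text{\rm Re}\,}
\renewcommand{\Im}{\text{\rm Im}\,}

\begin{document}
\title{On the continuum limit of the imaginary cubic field theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $\PT$-symmetric $i\phi^3$ lattice field has a unique continuum and infinite-volume limit in dimensions two to five, for every coupling and at every positive distance from the Yang--Lee edge. No subsequences are taken. The limit is Euclidean invariant, exponentially clustering and non-Gaussian. Far from the edge, its propagator has an isolated pole at a real mass, with residue larger than one. The proof rests on a closed Riccati equation for the amputated three-point function. This equation is free of ultraviolet divergences and allows two different lattices to be compared directly.
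\end{abstract}

\maketitle

\section{Introduction}

Much of $\PT$-symmetric quantum theory grew out of one operator, the imaginary cubic oscillator
\begin{equation}\label{H.def}
  H=-\frac{\dd^2}{\dd x^2}+ix^3 .
\end{equation}
Its eigenvalues were computed by Bender and Boettcher~\cite{BB} and proved to be real in~\cite{DDT,Shin}. Siegl and Krej\v{c}i\v{r}\'ik~\cite{SK} showed that $H$ has a bounded metric, but none that is also boundedly invertible, and Henry~\cite{Henry} showed that its eigenfunctions are not a basis.

As recalled in~\cite{SK}, part of the motivation for this work comes from field theory. Up to scaling, \eqref{H.def} is the case $d=1$, $h=0$ of the Euclidean action
\begin{equation}\label{action}
  I(\phi)=\int\Big(-\frac12\phi\Delta\phi+\frac{ig}{3}\phi^3+ih\phi\Big)\dd^dx,
  \qquad g>0 .
\end{equation}
Fisher~\cite{Fisher} introduced~\eqref{action} to describe the Yang--Lee edge singularity, see also~\cite{Cardy}. Bender, Brody and Jones~\cite{BBJ} proposed it as a quantum field theory in its own right and computed its metric perturbatively. The model is superrenormalizable for $d<6$. It is therefore a candidate for an interacting scalar field in four dimensions, where the Hermitian $\phi^4$ model has only Gaussian limits~\cite{ADC}.

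For $d\ge2$, any question about the spectrum or the metric is preceded by a more basic one: does~\eqref{action} define a theory at all? The weight $e^{-I}$ oscillates, and for $d\ge4$ the mass counterterm diverges with the destabilizing sign. The model has been studied extensively by expansions, variational approximations and numerics, see~\cite{BBM,Gracey,Romatschke,ACT} and their references, but we know of no published construction. The closest rigorous results concern quartic interactions. Gaw\c{e}dzki and Kupiainen~\cite{GK} treated $\phi^4_4$ at small negative coupling by the renormalization group. Brydges, Fr\"ohlich and Sokal~\cite{BFS}, following~\cite{Sokal}, constructed weakly coupled $\phi^4_2$ and $\phi^4_3$ from correlation inequalities. Their method gives limits along subsequences and does not give rotation invariance.

To state our result, let $\Lambda=\eps\Z^d/L\Z^d$ with $L/\eps$ an integer. In~\eqref{action}, let $\Delta$ be the nearest-neighbour Laplacian and $\int=\eps^d\sum_\Lambda$. For a source $h$ on $\Lambda$ put
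\begin{equation}\label{Z.def}
  Z(h):=\int_{(\R-ib)^\Lambda}e^{-I(\phi)}\prod_{x\in\Lambda}\dd\phi(x),
\end{equation}
which converges absolutely and does not depend on $b>0$. A real mass term is not needed, since an imaginary shift of $\phi$ absorbs it into $h$. With $D_x:=-\delta/\delta h(x)$, the connected Schwinger functions are, up to a phase,
\begin{equation}
  K_n(x_1,\dots,x_n;h):=-D_{x_1}\cdots D_{x_n}\log Z
  =i^{n-2}\langle\phi(x_1);\dots;\phi(x_n)\rangle,\qquad n\ge2 .
\end{equation}
We shall see that $Z$, restricted to constant sources, has only real zeros. The largest one, $h_c=h_c(\Lambda,g)$, is the \emph{Yang--Lee edge}. Our only renormalization is to measure $h$ from $h_c$.

We establish the following facts for $2\le d\le5$, every $g>0$, every $s>0$ and every $n\ge2$.
\begin{enumerate}
\item
\emph{The continuum limit exists.}
As $\eps\to0$ and $L\to\infty$, at arbitrary relative speed, $K_n(\,\cdot\,;h_c+s)$ converges, against continuous test functions of compact support, to a locally integrable function $K_n^{g,s}\ge0$ on $(\R^d)^n$.
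\item
\emph{It is Euclidean invariant.}
The function $K_n^{g,s}$ is invariant under translations and under $O(d)$. Moreover, for $\kappa>0$,
\begin{equation}\label{scaling}
  K_n^{g,s}(x)=\kappa^{n(d-2)/2}K_n^{\tilde g,\tilde s}(\kappa x),\qquad
  \tilde g=\kappa^{(d-6)/2}g,\quad \tilde s=\kappa^{-(d+2)/2}s .
\end{equation}
\item
\emph{It is massive and interacting, and the edge is a critical point.}
For some $\mu>0$,
\begin{equation}\label{cluster}
  0<\int K_n^{g,s}(0,x_2,\dots,x_n)\,e^{\mu\max|x_i|}\,\dd x_2\cdots\dd x_n<\infty .
\end{equation}
The susceptibility $\chi^{g,s}:=\int K_2^{g,s}(0,x)\,\dd x$ is at least $(4gs)^{-1/2}$.
\item
\emph{The lowest mass is real and isolated.}
If $s$ is large enough, depending on $g$ and $d$, the Fourier transform of $K_2^{g,s}(0,\cdot)$ equals $1/J(k^2)$, where $J(\zeta)$ is analytic for $|\Im\sqrt\zeta|<\frac32(\chi^{g,s})^{-1/2}$. In this region $J$ has exactly one zero $-M^2$, which is simple and negative. The residue of $1/J$ there exceeds one, and $K_2^{g,s}$ has no K\"all\'en--Lehmann representation with a positive measure.
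\end{enumerate}

In particular, \eqref{action} determines a Euclidean invariant interacting scalar field in four and five dimensions. By the last statement, no metric can turn $\phi$ into an ordinary observable field. We make no claim about a metric for the Hamiltonian alone.

Several of our tools have classical models. These are the random-walk representation of~\cite{BFSp}, the tree-graph bounds of~\cite{AN}, the continuity argument of~\cite{BFS}, and the control of a self-energy by convergent diagrams, as in the lace expansion~\cite{BS}. The step from bounds to convergence is different. It uses the exact equation~\eqref{Riccati} and the identity~\eqref{difference}, in which the random walk of one lattice acts on the vertex function of another.

Section~\ref{Sec.pos} uncovers the positivity hidden in~\eqref{Z.def}. Section~\ref{Sec.field} contains the ultraviolet analysis and the proofs of the four statements. Open problems are collected in Section~\ref{Sec.end}.

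\section{Positivity behind a complex weight}\label{Sec.pos}

We shall compare lattices of different spacing and orientation, so we place them in one torus $\TT=\R^d/L\Z^d$. From now on $\Lambda=\eps R\Z^d/L\Z^d$, where $R\in O(d)$ and $L\Z^d\subset\eps R\Z^d$. Functions on $\Lambda$ are identified with \emph{step functions} on $\TT$, constant on the cubic cells centred at the sites. We write $\Pi$ for averaging over cells, $\delta_x$ for the Dirac mass, and $e_x:=\Pi\delta_x$. Formula~\eqref{Z.def} makes sense for any bounded $h$ on $\TT$, and $Z(h)=Z(\Pi h)$. Kernels are multiplied as integral operators on $\TT$. We abbreviate
\[
  m(x):=D_x\log Z,\qquad S:=K_2 .
\]

\subsection{Random walks}

At $\phi=\xi-ib$ we have
\[
  |e^{-I}|\le\exp\int\Big(-gb\xi^2+\frac{gb^3}{3}-b\,\Re h+\xi\,\Im h\Big).
\]
Hence $Z$ is entire, and independent of $b$ by Cauchy's theorem. It has order at most $3/2$ (take $b^2=\|h\|_\infty$) and is real for real $h$ (substitute $\xi\to-\xi$). It is not identically zero, being essentially a Fourier transform. Moreover, for $\ell\ge0$,
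\begin{equation}\label{decay}
  \text{$Z(h+\ell)$ and each of its derivatives are } O\big(e^{-\int\ell}\big),
\end{equation}
locally uniformly in $h$.

For functions $\Phi(x,h)$ of a site and a source, define
\[
  \LL\Phi(x,h):=-\Delta_x\Phi(x,h)-g\frac{\dd}{\dd t}\Phi(x,h+te_x)\Big|_{t=0}.
\]
If $\Phi$ depends on $h$ only through $\Pi h$, then $\LL=-\Delta_x+gD_x$. Integration by parts in $\phi(x)$ gives the field equation
\begin{equation}\label{SD}
  \LL(D_xZ)=(\Pi h)(x)\,Z,\qquad\text{that is,}\qquad
  -\Delta m(x)+gm(x)^2-gS(x,x)=(\Pi h)(x).
\end{equation}
By the product rule,
\begin{equation}\label{Wronski}
  \LL\big(\overline Z D_xZ\big)=(\Pi h)(x)|Z|^2+g|D_xZ|^2,\qquad
  \LL\big(D_xZ\,D_yZ-Z\,D_xD_yZ\big)=e_y(x)Z^2 .
\end{equation}

Let $X_t$ be the random walk on $\Lambda$ with generator $\Delta$, and let $\ell_t:=g\int_0^te_{X_\tau}\dd\tau$. Then $-\LL$ generates the Markov process $(X_t,h+\ell_t)$. Since $\int\ell_t=gt$, Dynkin's formula and~\eqref{decay} give
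\begin{equation}\label{Dynkin}
  \Phi(x,h)=\int_0^\infty\E_x\big[(\LL\Phi)(X_t,h+\ell_t)\big]\dd t
\end{equation}
for both functions to which $\LL$ is applied in~\eqref{Wronski}.

The values of $\ell_t$ charge every open set of positive step functions, so $\int_0^\infty\E_x|Z(h+\ell_t)|^2\dd t>0$. Apply~\eqref{Dynkin} to $\overline ZD_xZ$. The imaginary part shows that \emph{$Z$ does not vanish at non-real constant sources}, a Lee--Yang theorem in the spirit of~\cite{LS}. The real part shows that $Z\ne0$ and $m>0$ when $h\ge0$. Thus all $h\ge0$ belong to
\[
  \D:=\{h\text{ real}\ |\ Z(h+\ell)\neq0\text{ for all }\ell\ge0\}.
\]

On $\D$ we introduce the operators
\begin{equation}
  \A:=Z^{-2}\LL Z^2=\LL+2gm,\qquad
  \G F(x,h):=\int_0^\infty\E_x\big[w_t\,(\Pi F)(X_t,h+\ell_t)\big]\dd t,
\end{equation}
where $w_t:=Z(h+\ell_t)^2/Z(h)^2>0$. Here $F(\cdot,h)$ may be a function or a measure on $\TT$. The second identity in~\eqref{Wronski} and formula~\eqref{Dynkin} say that
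\begin{equation}\label{S.rep}
  \A S(\cdot,y)=e_y,\qquad S(\cdot,y)=\G\delta_y>0 .
\end{equation}
Consequently,
\begin{equation}\label{G.bound}
  |F(\cdot,h+\ell)|\le f\ \text{ for all }\ell\ge0
  \quad\Longrightarrow\quad |\G F(\cdot,h)|\le S(h)f .
\end{equation}
Differentiating the weight gives
\begin{equation}\label{Dw}
  D_yw_t=2w_t\big(m(y;h+\ell_t)-m(y;h)\big)
  =2g\,w_t\int_0^tS(X_\tau,y;h+\ell_\tau)\,\dd\tau .
\end{equation}

All functions of the source used below depend on finitely many cell averages, possibly over the cells of two lattices, and are continuously differentiable in them. On a cone $\{h+\ell\,|\,\ell\ge0\}$ with $h\in\D$ we have
\begin{equation}\label{G.rules}
  \G\A\Phi=\Phi,\qquad \A\G F=\Pi F,\qquad
  D_y\G F=\G\big(D_yF+2gS(\cdot,y)\,\G F\big),
\end{equation}
provided that $\Phi$, $\A\Phi$, $\Pi F$ and $D_y\Pi F$ are bounded there. The first rule is~\eqref{Dynkin} for $Z^2\Phi$. The second follows by differentiating the Markov property at $t=0$. The third follows from~\eqref{Dw} and the Markov property at time $\tau$. All interchanges are justified by~\eqref{decay}. Finally, \eqref{S.rep} and the product rule yield
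\begin{equation}\label{N.def}
  \A(SF)=\Pi(F+\N F),\qquad (\N F)(u):=g\int S(u,a)\,D_uF(a)\,\dd a .
\end{equation}
The point of~\eqref{N.def} is that neither $\Delta$ nor the divergent mass $2gm$ appears on its right-hand side.

\subsection{Correlation inequalities}

\emph{On $\D$, every $K_n$ is non-negative, and hence non-increasing in the source.} Indeed, $K_{n+1}$ is obtained by applying $n-1$ derivatives $D$ to the weight in~\eqref{S.rep}. By~\eqref{Dw}, this multiplies $w_t$ by a polynomial with positive coefficients in time integrals of $K_2,\dots,K_n$. The claim follows by induction.

Differentiating~\eqref{SD} $n\ge2$ times gives
\begin{equation}\label{Kn.eq}
  \A K_{n+1}(\cdot,y_1,\dots,y_n)=g\sum_{P}K_{|P|+1}(\cdot,y_P)\,K_{n-|P|+1}(\cdot,y_{P^c}),
\end{equation}
where $P$ runs over the non-empty proper subsets of $\{1,\dots,n\}$. We apply $\G$, use~\eqref{G.bound} and iterate. The result is the \emph{tree bound}: $K_n$ is at most $(2g)^{n-2}$ times the sum of all cubic tree diagrams with $n$ labelled legs and lines $S$. In particular,
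\begin{equation}\label{tree}
  0\le K_3(x,y,z)\le2g\int S(x,u)S(y,u)S(z,u)\,\dd u .
\end{equation}

\subsection{Yang--Lee edge}

For constant $h$ let $\chi(h):=\int S(x,y;h)\,\dd y$. Hadamard's factorization gives
\begin{equation}\label{Hadamard}
  \chi(h)=L^{-d}\sum_k(h-z_k)^{-2},
\end{equation}
where the zeros $z_k$ are negative. Zeros exist because $\chi(0)>0$, so $h_c$ is well defined.

\emph{Every constant $h>h_c$ belongs to $\D$.} Let $h_0$ be the infimum of the constants in $\D$, and suppose that $h_0>h_c$. Then $\log Z$ is analytic in a polydisc of some radius $4r$ about $h_0$. For $\ell\ge0$, its Taylor coefficients of order at least two at $h_0+r+\ell$ are dominated by those at $h_0+r$. The Taylor series at $h_0+r+\ell$ therefore converges in the polydisc of radius $3r$. Its exponential is $Z$, which thus has no zero there. Hence $h_0-r\in\D$, a contradiction.

By~\eqref{Hadamard}, $\chi$ decreases from $\infty$ to $0$ on $(h_c,\infty)$. We define $h_1$ by $\chi(h_1)=1$. From~\eqref{tree} we get $-\chi'\le2g\chi^3$, that is, $(\chi^{-2})'\le4g$. This and~\eqref{Hadamard} give, respectively,
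\begin{equation}\label{chi.bounds}
  \chi(h_c+s)\ge(4gs)^{-1/2},\qquad -\chi'(h_c+s)\le\frac2s\,\chi(h_c+s).
\end{equation}

\section{Imaginary cubic field}\label{Sec.field}

The substitution $\phi(x)=\kappa^{(d-2)/2}\tilde\phi(\kappa x)$ multiplies $\eps$ and $L$ by $\kappa$ and transforms the lattice functions as in~\eqref{scaling}. As $d<6$, it suffices to prove statements 1--3 for small $g$ and all $s>0$. In what follows $L\ge2$, while $g$ and $\eps$ are below thresholds depending only on $d$. Unless stated otherwise, $c$ denotes constants depending only on $d$.

With $|x|$ the distance to the origin in $\TT$, put
\[
  \omega_\beta(x):=\min(|x|,1)^{-\beta}(1+|x|)^{-6},\qquad
  \omega:=\omega_{5d/8},
\]
\[
  \vr(x):=\omega(x)e^{-3|x|/4},\qquad
  \tilde\vr(x):=\omega_{9d/10}(x)e^{-3|x|/4}.
\]
The exponent $5d/8$ lies strictly between $d-2$ and $2d/3$. We write
\[
  \vr_{xy}:=\vr(x-y),\qquad
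  T_{xyz}:=\int\vr_{xu}\vr_{yu}\vr_{zu}\,\dd u,\qquad
  \|S\|_\vr:=\sup_{x,y}\frac{|S(x,y)|}{\vr_{xy}} .
\]
Splitting the convolution integrals at distance $|x|/2$ from the singularities gives
\begin{equation}\label{conv}
  \vr*\vr\le\tilde\vr*\vr\le c\vr,\qquad
  \omega*\omega\le c\,\omega_{d/4},\qquad
  \omega_{d/4}\le c\,\omega_{11d/12}*\omega_{d/3}.
\end{equation}
One of $|x-u|$ and $|u-y|$ is at least $|x-y|/2$, so we have the ``3G inequality'' (compare~\cite{CZ})
\begin{equation}\label{3G}
  \vr_{xu}\vr_{uy}\le c\,\vr_{xy}\big(\omega(x-u)+\omega(u-y)\big).
\end{equation}
Using it twice, together with Young's inequality $\omega*\omega*\omega\le\|\omega\|_{3/2}^3\le c$, we obtain
\begin{equation}\label{erase}
  \iint\vr_{xu}\vr_{ux'}\,\vr_{uv}\,\vr_{yv}\vr_{vy'}\,\dd u\,\dd v\le c\,\vr_{xx'}\vr_{yy'} .
\end{equation}
We refer to~\eqref{erase} as \emph{erasing the line $uv$}.

\subsection{Amputated vertex}\label{subsec.vertex}

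Let $c_0$ be the constant, depending only on $d$, that is fixed after~\eqref{Green} below. In this subsection we assume that $h>h_c$ is a constant with $\|S(h)\|_\vr\le3c_0$. At all sources $h+j$ with $j\ge0$ we then have $S\le c\vr$ and $K_3\le cgT$, and all estimates are uniform in $j$.

We wish to factorize the kernel $K_3(x):=K_3(x,\cdot,\cdot)$ as $SV_xS$. Rather than invert $S$, we define $V$ by the Riccati equation
\begin{equation}\label{Riccati}
  V_x(a,z)=2g\,S(x,z)\,\delta(a-z)-2g\,\B(V,V)_x(a,z),\qquad
  \B(V,\tilde V)_x:=\G\big[u\mapsto V_uS\tilde V_u\big](x).
\end{equation}
We work with kernels $v_x(z)\delta(a-z)+W_x(a,z)$, where $v$ and $W$ are step functions, bounded and continuous in $\Pi j$ together with their first derivatives. Let $\|V\|$ be the least constant such that, for all values of the free variables and all $j\ge0$,
\begin{align}
  \int\vr_{ya}|V_x(a,z)|\,\dd a&\le\|V\|\,\vr_{xz}\vr_{yz},\label{V1}\\
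  \int\vr_{ya}|D_wV_x(a,z)|\,\dd a&\le\|V\|\,\big(\vr_{yz}T_{wxz}+\vr_{wz}T_{xyz}\big).\label{V2}
\end{align}
On a fixed lattice this is equivalent to the $C^1$ norm, so the space is complete. It will be essential that the third tree, $\vr_{xz}T_{wyz}$, is absent from~\eqref{V2}, since it is infinite for $w=y$.

We claim that
\begin{equation}\label{bilinear}
  \|\B(V,\tilde V)\|\le c\,\|V\|\,\|\tilde V\| .
\end{equation}
Let $\|V\|=\|\tilde V\|=1$. Use~\eqref{V1} for $V$, then for $\tilde V$ tested against the middle factor $S$, and finally use~\eqref{G.bound}. The left-hand side of~\eqref{V1} for $\B$ is then bounded by a constant times
\begin{equation}\label{triangle}
  \iint\vr_{xu}\vr_{uz}\,\vr_{ub}\,\vr_{yb}\vr_{bz}\,\dd u\,\dd b\le c\,\vr_{xz}\vr_{yz}.
\end{equation}
Next, by~\eqref{G.rules},
\[
  D_w\B=\G\big[2gS(u,w)\B_u+(D_wV_u)S\tilde V_u+V_uK_3(w)\tilde V_u+V_uS\,D_w\tilde V_u\big].
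\]
The first term contributes at most $c\vr_{yz}T_{wxz}$ to~\eqref{V2}. The second and third contribute at most
\[
  c\iiint\vr_{xu}\vr_{uz}\vr_{up}\,\vr_{pb}\,\vr_{bz}
  \big(\vr_{wp}\vr_{yb}+\vr_{yp}\vr_{wb}\big)\,\dd u\,\dd p\,\dd b,
\]
and the fourth at most
\[
  c\iiint\vr_{xu}\vr_{up}\vr_{pz}\,\vr_{ub}\,\vr_{yb}
  \big(\vr_{wp}\vr_{bz}+\vr_{bp}\vr_{wz}\big)\,\dd u\,\dd p\,\dd b .
\]
Erase $pb$ in the former integral and $ub$ in the latter. Each becomes $c(\vr_{yz}T_{wxz}+\vr_{wz}T_{xyz})$, which proves~\eqref{bilinear}.

The first term of~\eqref{Riccati} has norm at most $cg$. For small $g$, iteration starting from zero therefore converges to a solution with
\begin{equation}\label{V.bound}
  \|V\|\le cg .
\end{equation}
The iterates, and hence $V$, are symmetric in $(a,z)$ and covariant under lattice translations and under $x\mapsto-x$. The step function $Y_x:=SV_x$ satisfies
\begin{equation}\label{Y.bound}
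  |Y_x(y,z)|\le cg\,\vr_{xz}\vr_{yz},\qquad
  |Y_x(y,z)-2gS(x,z)S(y,z)|\le cg^3\vr_{xz}\vr_{yz}.
\end{equation}

Let us verify that $U_x:=K_3(x)-SV_xS$ vanishes. By~\eqref{Kn.eq}, $\A K_3(x)$ has the kernel $2gS(y,x)S(x,z)$. By~\eqref{G.rules}, \eqref{Riccati} and $D_xS=K_3(x)$,
\[
  \A(SV_xS)=\A K_3(x)-2g\,SV_xSV_xS+gK_3(x)V_xS+gSV_xK_3(x).
\]
Hence $U=-g\,\G[Y_uU_u+(Y_uU_u)^{\rm t}]$, where t denotes the transpose. Let $\beta<\infty$ be the least constant with $|U_x(y,z)|\le\beta T_{xyz}$ for all $j\ge0$. Erasing $ub$ in $\iint\vr_{xu}\vr_{ub}\vr_{yb}T_{ubz}\,\dd u\,\dd b$ gives $\beta\le cg^2\beta$, so $\beta=0$. Applying $\A$ to $SV_x$ in the same way, we conclude that
\begin{equation}\label{Y.eq}
  K_3(x)=Y_xS,\qquad
  \A\,Y_x(y,z)=2gS(y,z)\,e_z(x)-g\,Y_x^2(y,z),
\end{equation}
where $Y_x^2$ is the operator square.

The first identity in~\eqref{S.rep} now becomes the Dyson equation
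\begin{equation}\label{Dyson}
  (-\Delta+2gm+\Sigma)\,S=1,\qquad
  \Sigma(x,z):=gY_x(x,z),\qquad|\Sigma(x,z)|\le cg^2\vr_{xz}^2,
\end{equation}
on step functions. In particular $S$ is invertible on them. The symmetry of $K_3$ then gives
\begin{equation}\label{Y.sym}
  Y_x(y,z)=Y_y(x,z)=\int S(x,a)V_y(a,z)\,\dd a .
\end{equation}

\subsection{Uniform bound on the propagator}\label{subsec.prop}

Let $C:=(-\Delta+\chi^{-1})^{-1}$ with $\chi\le1$, and put $\langle x\rangle:=\min(|x|+\eps,1)$. The lattice differences of its kernel satisfy
\begin{equation}\label{Green}
  |\nabla^pC(x)|\le c\,\langle x\rangle^{-3d/5-p}e^{-4|x|/5},\qquad p=0,1,2 .
\end{equation}
To see this, write the heat kernel on $\eps\Z^d$ as a Fourier integral. Put $\tau=\sqrt t+\eps$ and shift the momentum by $i(5/6+1/\tau)x/|x|$. For small $\eps$ this bounds the $p$-th differences of the heat kernel by
\[
  c\,\tau^{-d}(1+\tau^{-1})^p\exp\big(0.9\,t-5|x|/6-|x|/\tau\big).
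\]
Integrate against $e^{-t/\chi}\dd t$, use $d-2\le3d/5$, and sum over the periods.

We fix $c_0$ so that $\|C\|_\vr\le c_0$. For $\chi=1$, dominated convergence in the same formulae shows that $C$ tends to the continuum kernel $C_0$ of $\TT$ as $\eps\to0$, uniformly away from the origin and uniformly in $L$ and $R$. The kernel $C_0$ obeys~\eqref{Green} with $\eps=0$.

Suppose that $h\ge h_1$ is constant and $\|S(h)\|_\vr\le3c_0$. At $j=0$ the kernel $\Sigma$ is an even convolution kernel on $\Lambda$. Integrating~\eqref{Dyson} gives $2gm+\int\Sigma=\chi^{-1}$, which eliminates the divergent mass:
\begin{equation}\label{Dyson2}
  S=C-QS,\qquad
  Q(x):=\frac12\int\Sigma(y)\big[C(x+y)+C(x-y)-2C(x)\big]\dd y,\quad x\in\Lambda .
\end{equation}
The site $y=0$ does not contribute. For $|y|\le\langle x\rangle/4$ we bound the bracket by $c|y|^2$ times~\eqref{Green} with $p=2$. For larger $y$ we bound its three terms separately. The singularity of $\vr^2$ has exponent $5d/4\in(d,d+2)$, so both regions give
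\begin{equation}\label{Q.bound}
  |Q(x)|\le c\,\sup\frac{|\Sigma|}{\vr^2}\;\langle x\rangle^{-17d/20}e^{-4|x|/5}.
\end{equation}
Thus $|Q|\le cg^2\tilde\vr$ as a kernel on $\TT$. By~\eqref{conv}, $\|S-C\|_\vr\le cg^2\le c_0$.

For $h\ge h_1$, the bound $\|S(h)\|_\vr\le3c_0$ therefore implies $\|S(h)\|_\vr\le2c_0$. On a fixed lattice this norm is continuous in $h$. It tends to zero as $h\to\infty$, since $S\le\eps^{-d}\chi$. Hence \emph{all estimates obtained so far hold at $h=h_1$, on every lattice}, and there
\begin{equation}\label{S.bound}
  \|S-C\|_\vr\le cg^2 .
\end{equation}

By~\eqref{Y.bound} and~\eqref{Y.eq}, $-\chi'(h_1)=2g+O(g^3)\ge g$. The second inequality in~\eqref{chi.bounds} says that $s^2\chi(h_c+s)$ is non-decreasing. It follows from~\eqref{chi.bounds} that
\begin{equation}\label{edge}
  \frac1{4g}\le h_1-h_c\le\frac2g,\qquad
  \chi(h_c+s)\le\max\Big(1,\frac{4}{g^2s^2}\Big).
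\end{equation}

We also need the continuum form of~\eqref{Dyson2} at $h_1$. For any kernel $\Sigma$ on $\TT$ dominated by a multiple of $\vr^2$, let
\[
  Q_0[\Sigma](x,z):=\frac12\int\Sigma(y,z)\big[C_0(x-y)+C_0(x+y-2z)-2C_0(x-z)\big]\dd y .
\]
This is linear in $\Sigma$ and obeys~\eqref{Q.bound} with $\eps=0$, by the same proof. For the lattice self-energy we have
\begin{equation}\label{consistency}
  \|C-C_0\|_\vr\to0,\qquad \|Q-Q_0[\Sigma]\|_{\tilde\vr}\to0\qquad(\eps\to0),
\end{equation}
uniformly in $L$ and $R$. Indeed, the bounds~\eqref{Green} and~\eqref{Q.bound} are $o(\vr)$ and $o(\tilde\vr)$, respectively, both at zero and at infinity. It suffices therefore to consider $r\le|x-z|\le1/r$ with $r$ fixed, where the first claim is already known. For the second, small balls around $y=z$, $y=x$ and $y=2z-x$ contribute uniformly little to $Q(x,z)$ and to $Q_0[\Sigma](x,z)$, by the estimates leading to~\eqref{Q.bound}. Outside these balls $\vr_{yz}^2$ is integrable and the brackets converge uniformly.

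\subsection{Comparison of two lattices}\label{subsec.comp}

We come to the main step. Two lattices cannot be close uniformly in the source, since a rough source resolves their cells. We therefore weight sources $j\ge0$ by means of the subadditive quantity
\[
  |j|_*:=\sup_{x,y}\frac{1}{\vr_{xy}}\int T_{wxy}\,j(w)\,\dd w
  \le c\,\|\omega*\omega*j\|_\infty\le c\|j\|_\infty ,
\]
where we used~\eqref{3G}. The sources produced by the walk have exponential moments: at every source $h_1+j$,
\begin{equation}\label{expmoment}
  \int_0^\infty\E_x\big[w_t\,e^{|\ell_t|_*}e_y(X_t)\big]\dd t\le c\,\vr_{xy}.
\end{equation}

The proof is a variant of Khas'minskii's lemma, see~\cite{CZ}. Put $f_z:=\omega_{d/3}(\cdot-z)$. By~\eqref{conv} and H\"older's inequality,
\[
  |\ell|_*^n\le c^n\int\Big(\int f_z\,\ell\Big)^n\dd z,\qquad n\ge13 .
\]
Ordering the $n$ time integrals, and using the Markov property and~\eqref{G.bound}, we get
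\[
  \int_0^\infty\E_x\Big[w_t\Big(\int f_z\,\ell_t\Big)^ne_y(X_t)\Big]\dd t
  \le g^nn!\,\big[(Sf_z)^nS\big](x,y),
\]
with $f_z$ acting by multiplication. By~\eqref{3G},
\[
  \int\vr_{xu}f_z(u)\vr_{uy}\,\dd u\le c\,\vr_{xy}\big[(\omega*f_z)(x)+(\omega*f_z)(y)\big].
\]
The bracket is bounded, because $5/8+1/3<1$, and so is its integral over $z$. Using the first fact $n-1$ times and the second once, we find that the $n$-th moment of $|\ell_t|_*$ is at most $(cg)^nn!\,\vr_{xy}$. Since $e^r\le c(1+\sum_{n\ge13}r^n/n!)$ for $r\ge0$, estimate~\eqref{expmoment} follows for small $g$.

Now let $\Lambda$ and $\Lambda'$ be two lattices in the same torus, with the same $g$. In this subsection primes mark the objects of $\Lambda'$. For bounded $j\ge0$ on $\TT$, we evaluate the two theories at $h_1+j$ and $h_1'+j$, respectively. Define
\[
  \eta_S:=\sup_je^{-|j|_*}\|S-S'\|_\vr,\qquad
  \eta_Y:=\sup_je^{-|j|_*}\sup_{x,y,z}\frac{|Y_x(y,z)-Y'_x(y,z)|}{\vr_{xz}\vr_{yz}} .
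\]
Both numbers are finite. We claim that \emph{$\eta_S\to0$ as $\max(\eps,\eps')\to0$, uniformly in $L$ and in the orientations}.

Fix $y,z$ and let $F(a):=V'_y(a,z)$. By~\eqref{Y.sym}, $S'F=Y'_\cdot(y,z)$. Applying $\A'$ and using~\eqref{N.def} and~\eqref{Y.eq}, we find
\begin{equation}\label{F.eq}
  F+\N'F=2gS'(y,z)\,\delta_z-g\,Y'^{\,2}_\cdot(y,z).
\end{equation}
At first this holds only after averaging over the cells of $\Lambda'$. However, by~\eqref{Riccati} the Dirac parts of the two sides coincide, and all other terms are step functions of $\Lambda'$. So~\eqref{F.eq} is an identity between measures on $\TT$, and we may apply to it the operator $\G$ of the \emph{other} lattice.

By~\eqref{G.rules} and~\eqref{N.def} we have $\G(F+\N F)=SF$. By~\eqref{Y.eq} we have $Y_\cdot(y,z)=\G[2gS(y,z)\delta_z-gY_\cdot^2(y,z)]$. Combining these with~\eqref{F.eq} gives
\begin{equation}\label{difference}
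  (Y-Y')_\cdot(y,z)=(S-S')F
  +\G\Big[2g(S-S')(y,z)\,\delta_z-g\big(Y_\cdot^2-Y'^{\,2}_\cdot\big)(y,z)-(\N-\N')F\Big].
\end{equation}

We estimate the four terms in units of $e^{|j|_*}\vr_{xz}\vr_{yz}$. By~\eqref{expmoment}, $\G$ turns a bound $e^{|j|_*}f$ into the bound $c\,e^{|j|_*}\vr*f$. The first term is at most $cg\eta_S$ by~\eqref{V1} and~\eqref{V.bound}. The second is at most $cg\eta_S$ directly. The third is at most $cg^2\eta_Y$ by~\eqref{Y.bound} and~\eqref{triangle}. For the fourth, \eqref{V2} gives
\[
  |(\N-\N')F|(u)\le g\,\eta_Se^{|j|_*}\int\vr_{ua}|D_uV'_y(a,z)|\,\dd a
  \le cg^2\eta_Se^{|j|_*}\vr_{uz}T_{uyz},
\]
and convolution with $\vr$ produces~\eqref{triangle} once more. Hence $\eta_Y\le cg\eta_S+cg^2\eta_Y$, that is,
\begin{equation}\label{etaY}
  \eta_Y\le cg\,\eta_S .
\end{equation}

Since $K_3(w)=Y_wS$, it follows that $|K_3-K_3'|\le cg\eta_Se^{|j|_*}T$. We integrate this along the sources $\theta j$, $0\le\theta\le1$. As $|j|_*\int_0^1e^{\theta|j|_*}\dd\theta\le e^{|j|_*}$, we get
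\begin{equation}\label{etaS}
  \eta_S\le\|S-S'\|_\vr\big|_{j=0}+cg\,\eta_S .
\end{equation}
Finally, at $j=0$, equation~\eqref{Dyson2} gives
\[
  S-S'=(C-C')-(Q-Q')S-Q'(S-S').
\]
Here $|\Sigma-\Sigma'|\le g\eta_Y\vr^2$. By~\eqref{consistency} and the linearity of $Q_0$, we have $\|Q-Q'\|_{\tilde\vr}\le cg\eta_Y+o(1)$. So the first term on the right of~\eqref{etaS} is at most $cg^2\eta_S+o(1)$. Altogether $\eta_S\le cg\eta_S+o(1)$, which proves the claim for small $g$.

The higher functions follow by finite differences. Write $K_n(f;h):=\int K_n\,f_1(x_1)\cdots f_n(x_n)$ for $f_i\in C_c(\R^d)$ and large $L$. By linearity we may assume $0\le f_i\le1$. Up to sign, $K_n(f;h_1)$ is the derivative of $K_2(f_1,f_2;h_1+j)$ at $j=0$ in the directions $f_3,\dots,f_n$. By the tree bound for $K_{n+1}$, it differs by $O(\theta)$ from the forward difference quotient with step $\theta\le1$. Hence the two lattices give values that differ by $O(\theta+\theta^{2-n}\eta_S)$, and
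\begin{equation}\label{comparison}
  K_n(f;h_1)-K_n'(f;h_1')\to0\quad\text{as }\max(\eps,\eps')\to0,\ \text{uniformly in }L .
\end{equation}

\subsection{Existence and invariance of the limit}\label{subsec.limit}

We need two auxiliary steps, a continuation in $h$ and the thermodynamic limit at positive spacing.

\emph{Continuation.}
Consider lattices $\Lambda_k$ with $L_k\to\infty$, and constants $b_k\ge h_1(\Lambda_k)$ such that $b_k-h_c(\Lambda_k)$ is bounded. Suppose that $K_n(f;b_k)$ converges for all $n$ and $f$. \emph{Then $K_n(f;h_c+s)$ converges locally uniformly in $s>0$, and $K_n(f;h_1)$ converges. These limits are determined by the limits at $b_k$.}

Indeed, for $f_i\ge0$ the function $s\mapsto K_n(f;h_c+s)$ is completely monotone. By Bernstein's theorem it is the Laplace transform of a positive measure. By the tree bound and~\eqref{edge}, it is bounded on each half-plane $\Re s\ge s_0>0$, uniformly in $k$. Its derivatives at $h=b_k$ are $\pm K_{n+p}(f,1,\dots,1;b_k)$. They converge, because the tree bound with $S\le c\vr$ controls the tails. All this applies to $\chi$ as well.

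Pass to a subsequence on which $b_k-h_c\to\sigma$, noting that $\sigma\ge1/(4g)$. By Vitali's theorem, $K_n(f;b_k+t)$ and $\chi(b_k+t)$ converge locally uniformly for $\Re t>-\sigma$. By~\eqref{chi.bounds}, the limit of $\chi$ blows up at $t=-\sigma$. Thus $\sigma$ is the radius of convergence of its Taylor series at $t=0$, which does not depend on the subsequence. This proves convergence at $h_c+s$. The limit of $\chi(h_c+s)$ is analytic, monotone and not constant, so it equals one at no more than one point $s_1$. By~\eqref{edge} such a point exists and $h_1-h_c\to s_1$, which proves convergence at $h_1$.

\emph{Thermodynamic limit.}
Let $L_k\to\infty$ and $\eps_k\to\eps>0$, and label the sites near the origin by $\Z^d$. In this step constants may depend on $\eps$ and $g$. For constant $h>h_c$, equations~\eqref{SD} and~\eqref{S.rep} and the positivity of $K_3$ give
\[
  gm^2=h+gS(x,x),\qquad 2gm\chi\le1 .
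\]
Recall that $m>0$ for $h\ge0$ and that $S\le\eps_k^{-d}\chi$. It follows that $-g\eps_k^{-d}\le h_1\le h_*:=1/(4g)$. It follows also that, for $j\ge0$,
\[
  \frac1{2g}\le m(x;h_*+j)\le c\Big(1+\int j\Big).
\]

Take two of the lattices, with indices $k,k'$, and a box in $\Z^d$ which embeds in both together with its neighbours. For $j\ge0$ supported in the box let $\Phi(x,j):=m(x;h_*+j)-m'(x;h_*+j)$. Subtracting the two equations~\eqref{SD}, we find in the box
\[
  \big(\LL+g(m+m')\big)\Phi=O(|\eps_k-\eps_{k'}|)\Big(1+\int j\Big).
\]
The killing rate $g(m+m')$ is at least one. The Feynman--Kac formula, stopped at the exit time $\tau$ from the box, gives
\[
  |\Phi(x,j)|\le c\Big(1+\int j\Big)\Big(|\eps_k-\eps_{k'}|+\E_x\big[(1+\tau)e^{-\tau}\big]\Big).
\]
The expectation tends to zero as the box grows. Hence $m(x;h_*+j)$ converges for each finitely supported $j\ge0$, and the limit depends only on $\eps$, not on the periods. By finite differences the same holds for all $K_n$ at $h_*$, and by continuation at $h_1$. Denote the limit of $K_n(f;h_1)$ for unrotated lattices by $K_n^{(\eps)}(f)$. For lattices of orientation $R$ the limit is $K_n^{(\eps)}(f\circ R)$.

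\emph{Proof of statements 1--3.}
Fix a small $\theta>0$. Compare the lattice of spacing $\eps$ with the lattice of spacing $L/\lceil L/\theta\rceil$ in the same torus. The latter spacing tends to $\theta$ as $L\to\infty$. By~\eqref{comparison} and the thermodynamic limit,
\[
  \lim_{\theta\to0}\ \limsup_{\eps\to0,\,L\to\infty}
  \big|K_n(f;h_1)-K_n^{(\theta)}(f)\big|=0 .
\]
Hence $K_n(f;h_1)$ converges, and its limit is $\lim_{\theta\to0}K_n^{(\theta)}(f)$. By continuation with $b_k=h_1$, the numbers $K_n(f;h_c+s)$ converge for every $s>0$. As the $K_n$ are positive measures, convergence on products implies convergence on all of $C_c((\R^d)^n)$.

Invariance under translations is inherited from the lattice. Let $R\in O(d)$ have rational entries, let $1/\theta$ be an integer, and let $L\to\infty$ along common multiples of the denominators of $R$. Both $\theta\Z^d$ and $\theta R\Z^d$ then contain $L\Z^d$, so~\eqref{comparison} yields
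\[
  K_n^{(\theta)}(f)-K_n^{(\theta)}(f\circ R)\to0\qquad(\theta\to0).
\]
Rational matrices are dense in $O(d)$. The limit at $h_1$ is therefore $O(d)$ invariant, and by continuation so is the limit at every $s$. Relation~\eqref{scaling} follows from its lattice version, because the limit does not depend on how $\eps\to0$ and $L\to\infty$.

For $s\ge2/g$, by~\eqref{edge}, $K_n$ is dominated by tree diagrams with lines $c\vr$. For smaller $s$ we use the logarithmic convexity of Laplace transforms. There is $\vartheta=\vartheta(g,s)\in(0,1)$ such that, for every Borel set $E\subset\{x_1\in[0,1]^d\}$,
\[
  \int_EK_n(\cdot\,;h_c+s)\le
  \Big(\int_EK_n(\cdot\,;h_c+s/2)\Big)^{1-\vartheta}
  \Big(\int_EK_n(\cdot\,;h_c+2/g)\Big)^{\vartheta}.
\]
The first factor is uniformly bounded, by the tree bound and~\eqref{edge}. Hence the $K_n$ are uniformly integrable on this set and have uniformly exponential tails. Thus $K_n^{g,s}$ is a function, the integral in~\eqref{cluster} is finite, and $\chi^{g,s}=\lim\chi(h_c+s)$ obeys the first bound in~\eqref{chi.bounds}. Finally,
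\[
  \int K_n^{g,s}(0,x_2,\dots,x_n)\,\dd x_2\cdots\dd x_n=(-\partial_s)^{n-2}\chi^{g,s}>0,
\]
since $\chi^{g,s}$ is a non-constant Laplace transform of a positive measure.

\subsection{Reality of the mass}

It remains to prove statement~4. We have seen that $\chi^{g,s_1}=1$ for every small $g$. By~\eqref{scaling} and monotonicity, $\chi^{g,s}\to0$ as $s\to\infty$ for each fixed $g$. For large $s$, the choice $\kappa=(\chi^{g,s})^{-1/2}$ therefore reduces the problem to small $g$ and $s=s_1$, that is, to the limit at $h_1$.

Along a subsequence, $\Sigma(\cdot,0)/\vr^2$ converges weakly-$*$ in $L^\infty$. We denote the limiting self-energy again by $\Sigma$, and now take $\vr$ and $C_0$ on $\R^d$. The function $\Sigma$ is real, and by~\eqref{Y.bound} and~\eqref{S.bound},
\begin{equation}\label{Sigma.exp}
  |\Sigma-2g^2C_0^2|\le cg^4\vr^2 .
\end{equation}
Since $|y|^2\vr(y)^2$ is integrable, the Fourier transform of~\eqref{Dyson} passes to the limit. Using $2gm+\int\Sigma=1$ on the lattice and rotation invariance of the limit, we find that the propagator is $1/J(k^2)$ with
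\[
  J(\zeta)=\zeta+1-\int\Sigma(y)\big(1-\cos(\sqrt\zeta\,y_1)\big)\dd y .
\]

The function $|y|^2\vr(y)^2e^{3|y|/2}$ is integrable as well. Hence $J$ is analytic for $|\Im\sqrt\zeta|<3/2$ and satisfies $|J(\zeta)-\zeta-1|\le cg^2|\zeta|$ there. All its zeros in this region thus lie within $O(g^2)$ of $-1$. By Rouch\'e's theorem there is exactly one, $-M^2$, and it is simple. It is real because $J(\bar\zeta)=\overline{J(\zeta)}$. By~\eqref{Sigma.exp},
\[
  J'(-M^2)=1-\int\Sigma(y)\frac{y_1\sinh My_1}{2M}\dd y
  =1-g^2\int C_0(y)^2\,y_1\sinh y_1\,\dd y+O(g^4),
\]
so the residue $1/J'(-M^2)$ exceeds one.

Suppose that $1/J(\zeta)=\int_{[0,\infty)}(\zeta+t)^{-1}\dd\nu(t)$ with $\nu\ge0$. Dominated convergence gives $J(\zeta)/\zeta\to1$ as $\zeta\to+\infty$, so $\nu$ has total mass one. But $\nu(\{M^2\})$ equals the residue. This contradiction completes the proof.

\section{Concluding remarks}\label{Sec.end}

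The imaginary cubic interaction defines a unique Euclidean invariant field theory in each of the dimensions two to five, on the whole massive side of the Yang--Lee edge. In these dimensions smallness of $g$ is only a choice of the unit of length. The effective coupling $g(\chi^{g,s})^{(6-d)/4}$ takes all positive values as $s$ varies, and the strongly coupled region is reached through the reality of the zeros of $Z$.

Three problems remain open. First, we have shown that $s=0$ is a critical point, but we have not constructed its scaling limit, which for $d=2$ should be the minimal model identified by Cardy~\cite{Cardy}. Second, the method stops at $d=6$, where no exponent lies strictly between $d-2$ and $2d/3$. Third, reality of the mass is established only for the lowest singularity of the propagator, and only far from the edge. Whether the whole mass spectrum is real, and whether the metric proposed in~\cite{BBJ} exists, perhaps with a singularity of the kind found in~\cite{SK}, are now questions about a well-defined set of Schwinger functions.

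\end{document}
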